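# Flat energy histogram growth with guaranteed accuracy for interacting self-avoiding walks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a flat energy histogram growth algorithm for interacting self-avoiding walks on the square lattice. We prove, without any scaling hypothesis, that it estimates the density of states to relative accuracy $\varepsilon$ in $\varepsilon^{-2}\exp(O(\log^5N))$ operations. The guarantee covers every energy level outside a low energy tail that holds less than a fraction $\exp(-N/\log^2N)$ of the $N$-step walks. For small fixed $\delta$, it extends $c\delta N$ levels past the median, on the attractive side, at cost $\varepsilon^{-2}\exp(N^{O(\delta)})$.

---

Monte Carlo sampling at one temperature explores only a narrow band of energies. Flat histogram methods, such as the multicanonical and Wang–Landau algorithms [1], spread the samples over many levels and thereby estimate the density of states (DOS). A flat histogram does not, however, certify that the estimate is accurate. This letter addresses accuracy for lattice polymers.

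A linear polymer is modelled by a self-avoiding walk (SAW), called simply a walk below. Let $m(\omega)$ be the number of contacts of a walk $\omega$, that is, of nonbonded nearest neighbour pairs. Assigning the energy $-m(\omega)$ gives the interacting self-avoiding walk (ISAW). On the square lattice, let $g_N(m)$ count the $N$-step walks from the origin with $m$ contacts, $0\le m\le N$, and put
$$Z_N(\beta)=\sum_m g_N(m)e^{\beta m},\qquad c_N=Z_N(0).$$

Growth algorithms for $g_N(m)$ descend from Rosenbluth sampling and its pruned and enriched form [2]. They include flatPERM [3], the flat histogram Interacting Growth Walk of Ponmurugan, Sridhar, Narasimhan and Murthy [4], and multicanonical ensemble growth [5]. These works establish accuracy numerically.

Rigorous results mostly concern $c_N$. Zbarsky [6] computes it exactly in time $\exp(O(\sqrt{N\log N}))$. Randall and Sinclair [7] approximate it in time polynomial in $N$ and $\max_{j+k\le N}c_jc_k/c_{j+k}$. Recently Lu [9] improved the Hammersley–Welsh bound [8] to $c_N\le\mu^N\exp(e^{C\sqrt{\log N}})$, where $\mu$ is the connective constant. This bounds the cost of [7] by $\exp(e^{C\sqrt{\log N}})$. Uniform sampling, however, misses the exponentially rare levels for which flat histograms are designed.

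In this letter we obtain a quasi-polynomial guarantee that includes such levels. Let $m_\delta$ be the largest $m$ for which at least $e^{-\delta^2N}c_N$ walks have $m$ or more contacts. The positive constants $c,C$ are absolute and may change from line to line.

**Theorem 1.** *There is $\delta_0>0$ such that the following holds for all large $N$, for $1/\log N\le\delta\le\delta_0$ and for $0<\varepsilon<1$. The algorithm below uses at most*
$$\varepsilon^{-2}\exp\big(CN^{C\delta}\log^5N\big)\tag{1}$$
*arithmetic operations and random draws.*

*(a) With probability at least $3/4$, it estimates all $g_N(m)$, $0\le m\le m_\delta$, within a factor $1\pm\varepsilon$.*

*(b) For each such $m$ it returns one sample, whose law is within $\varepsilon$ in total variation of the uniform law on walks with $m$ contacts.*

*The median contact number is at least $cN$, and $m_\delta$ exceeds it by at least $c\delta N$.*

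For $\delta=1/\log N$ the cost (1) is $\varepsilon^{-2}\exp(O(\log^5N))$. For small fixed $\delta$ it is far below $\exp(\sqrt N)$.

The algorithm uses standard population resampling [11]. Fix a growth parameter $\beta$, and start with $M$ walks of length zero and a common weight $A_0=1$. At stage $n$:

1. List all self-avoiding one-step extensions of the $M$ walks. Give each the weight $e^{\beta\Delta m}$, where $\Delta m$ counts its new contacts.
2. If these weights sum to $S$, put $A_{n+1}=A_nS/M$.
3. Draw the next $M$ walks independently from the list, with probabilities proportional to the weights.

If $S=0$, the run ends with weight zero and an empty histogram. Writing $H_\beta(m)$ for the final histogram, the estimator is
$$g_N^{\rm est}(m)=A_N\,e^{-\beta m}H_\beta(m)/M.\tag{2}$$

Make one run for each $\beta$ in a grid of spacing $1/N$, and let $\beta(m)$ maximize $H_\beta(m)$. Then repeat all runs independently. For level $m$, evaluate (2) in the second run at $\beta(m)$, and return a uniformly chosen member of bin $m$. An empty bin counts as a failure. The range of the grid and the value of $M$ are fixed in the proof.

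The analysis rests on a partition function bound. Let $z=z(\beta)$ be the radius of convergence of $\sum_nZ_n(\beta)z^n$, and put
$$w(\omega)=z^{|\omega|}e^{\beta m(\omega)},\qquad \zeta_n=z^nZ_n(\beta).$$
For $\beta\le1$ we have $1/9\le z\le1$.

**Theorem 2.** *There is $\beta_0>0$ such that, for all $\beta\le\beta_0$ and $N\ge2$,*
$$1/C\le\zeta_N\le\exp\big(CN^{C\max(\beta,0)}\log^5N\big).\tag{3}$$

We first control weak attraction. We then bound the weight of a single turn of a walk by a matching argument, which is the main new step. A decoupling due to Lu [9] gives Theorem 2. Finally we show that each required level is well populated at some growth parameter.

Write $x$ for the horizontal coordinate, which we also call the column. The first lemma adapts the plaquette flips of Hammond and Helmuth [10] from attraction between parallel bonds to attraction between sites. Let $I(\xi,V)$ count adjacent pairs with one site on $\xi$ and the other in $V$.

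**Lemma 1.** *There is $\beta_1\in(0,1]$ with the following property. Let $0\le\beta\le\beta_1$, let $D$ be a union of consecutive columns, and let $V\subset D$ be finite and connected. For any two fixed endpoints,*
$$\sum_{\xi\subset D\setminus V,\ |\xi|=n}w(\xi)e^{\beta_1I(\xi,V)}\le C\sum_{\xi'\subset D,\ |\xi'|\ge n}100^{\,n-|\xi'|}w(\xi'),$$
*where both sums run over walks with these endpoints.*

*Proof.* We may assume $|V|\ge2$. Let $v\in V$ be adjacent to a site $u$ of $\xi$ but to neither endpoint. Then $\xi$ has a bond $uu'$ perpendicular to $uv$. Put $v'=v+u'-u$.

- If $v'\notin\xi$, replace the bond $uu'$ by the path $u,v,v',u'$.
- If $u'v'$ is a bond of $\xi$, replace the site $u'$ by $v$.
- Otherwise $v'$ has a bond perpendicular to $vv'$ pointing away from $u'$. Repeat with $v'$ and this bond.

The procedure moves around $v$ in one direction. It stops because $v$ has a neighbour in $V$. The resulting move puts $v$ on the walk, stays in $D$, and acts within the $3\times3$ box centred at $v$.

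Let $G(\xi)$ be a largest class of such sites $v$ modulo $4\mathbb Z^2$. Then $I\le64|G|+32$, and the corresponding boxes are disjoint and nonadjacent. For $S\subset G$, perform the moves at $S$ to obtain $\xi'$.

The components of $\xi'\cap V$ have at most two sites and correspond bijectively to $S$. Hence, for an absolute constant $B$, at most $B^{|S|}$ pairs $(\xi,S)$ give the same $\xi'$. Also $w(\xi)\le B^{|S|}w(\xi')$ and $0\le|\xi'|-n\le2|S|$. With $\lambda=10^{-4}B^{-2}$,
$$\sum_\xi w(\xi)(1+\lambda)^{|G|}=\sum_{\xi,S}w(\xi)\lambda^{|S|}\le\sum_{\xi'}100^{\,n-|\xi'|}w(\xi').$$
Choose $\beta_1$ with $e^{64\beta_1}\le1+\lambda$. ∎

Set $\beta_0=\beta_1/2$ and assume $\beta\le\beta_0$ from now on. Let $h_n$ be the total weight of $n$-step *half-plane walks*, those from the origin that stay in $x\ge0$. A step creates at most three contacts, so $\zeta_{n+1}\le81\zeta_n$ and $h_{n+1}\le81h_n$. Lemma 1 therefore gives, for every walk $\eta$,
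$$\sum_{\omega\text{ extends }\eta\text{ by }k\text{ steps}}\frac{w(\omega)}{w(\eta)}\le C\zeta_k .\tag{4}$$
Cutting a walk at a leftmost site gives in the same way
$$\zeta_n\le C\sum_kh_kh_{n-k}.\tag{5}$$
For $\beta\le0$ both inequalities follow by dropping the mutual interaction. By (4), $C\zeta_n$ is submultiplicative. Its growth rate is one, so Fekete's lemma proves the lower bound in (3).

We turn to reflections. For a path $\omega$, let $\omega^t$ be obtained by reflecting the sites from time $t$ onward in the column of $\omega_t$. These operations are commuting involutions. Step $t$ is the step from time $t-1$ to time $t$.

Fix a length $n$ and a set $\Xi$ of pairs of nonconsecutive times. For $\beta\le0$, call a walk *admissible* if no pair in $\Xi$ is a contact. For $\beta>0$, call it admissible if every pair in $\Xi$ is a contact. Then
$$e^{\beta m(\omega)}=\sum_\Xi\nu(\Xi)\,\mathbf 1[\omega\text{ is admissible}].\tag{6}$$
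For $\beta\le0$, $\nu$ is the law that includes each pair independently with probability $1-e^\beta$. For $\beta>0$, $\nu(\Xi)=(e^\beta-1)^{|\Xi|}$.

Fix also integers $X$ and $\rho\ge1$, and call $\{x\ge X-2\rho\}$ the *zone*. Let $\mathcal A$ consist of the admissible walks from the origin that lie in $x\le X$ and satisfy:

(T) Between any two visits to the zone, these visits included, the walk stays strictly to the right of both its endpoints.

An upward step $s$ is a *past record* if $x_s\ge X-\rho$ and $x_i\le x_s$ for all $i<s$. An upward step $t$ is a *future record* if $x_i\le x_t$ for all $i>t$. The next lemma is a version, for records and with contacts, of Lu's paired reflection [9, Lemma 3.2].

**Lemma 2.** *Let $\omega$ be admissible and $s<t$. Suppose that $\omega^s,\omega^t\in\mathcal A$, that $s$ is a past record of $\omega^s$, and that $t$ is a future record of $\omega^t$. Then $\omega^{st}$ is an admissible walk.*

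*Proof.* Let $a,b$ be the columns of $\omega_s,\omega_t$. Both $b$ and $2a-b$ are at most $X$, and $a\ge X-\rho$. Hence steps $s$ and $t$, and the columns between them, lie in the zone of both $\omega^s$ and $\omega^t$.

Hold fixed the middle part $R=(\omega_s,\dots,\omega_{t-1})$. Let $P^-,P^+$ be the earlier sites, placed by reflection to the left or right of column $a$. Let $F^-,F^+$ be the later sites, placed to the left or right of column $b$. Then
$$\omega=P^-RF^+,\qquad \omega^t=P^-RF^-,$$
while $P^+RF^+$ and $P^+RF^-$ are mirror images of $\omega^s$ and $\omega^{st}$.

We claim that a site $v\in P^+$ off column $a$ is neither equal nor adjacent to a site $v'\in F^-$ off column $b$. Suppose otherwise. Then $a<x(v)\le b$ and $a\le x(v')<b$.

For a path $\Gamma$ and a site $q\notin\Gamma$, let $n_\pm(\Gamma,q)$ be the parity of the number of bonds of $\Gamma$ above $q$ that join column $x(q)$ to column $x(q)\pm1$. For sites off $\Gamma$ we have three elementary facts:

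- A vertical step preserves $n_\pm$.
- The value of $n_+$ at a site equals that of $n_-$ at its right neighbour.
- We have $n_+=n_-$ unless an endpoint of $\Gamma$ lies above $q$ in its column.

It follows that $n_+(R,\cdot)$ is constant along $F^+$. The constant is zero, since by (T) $F^+$ ends to the right of all of $R$. The site $\omega_t$ lies just above the end of $R$, so $n_-(R,\omega_t)=0$ too.

Put $\Gamma=P^-R$. As $P^-$ lies in $x\le a<b$, we get $n_-(\Gamma,\omega_t)=0$. By (T), the part of $F^-$ from $\omega_t$ to $v'$ stays strictly to the right of the start of $\Gamma$. Transporting the parity along this part gives $n_+(R,v')=n_+(\Gamma,v')=0$.

Now rotate by $180^\circ$ and reverse time. The same argument shows that $R$ has an even number of bonds *below* $v$ between columns $x(v)-1$ and $x(v)$. In total $R$ crosses this gap an odd number of times, so $n_-(R,v)=1$. The three facts give $n_-(R,v)=n_+(R,v')$, a contradiction. This proves the claim. By mirror symmetry it also holds for $P^-$ and $F^+$.

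Each pair of times is in one of three relations: coincident, adjacent or neither. For the pairs covered by the claim, the relation is "neither" in both $\omega^{st}$ and $\omega$. Every other pair has the same relation in $\omega^{st}$ as in $\omega^s$ or in $\omega^t$. Hence $\omega^{st}$ is self-avoiding and admissible. ∎

**Lemma 3.** *Consider the walks $\alpha\in\mathcal A$ that have an upward step $t$ in their rightmost column, with $x_t\ge X-\rho$ and $\alpha^t$ admissible. They inject into the admissible walks by a map $\alpha\mapsto\alpha^s$, where $s=s(\alpha)\le t$ is a past record.*

*Proof.* Form a bipartite graph with $\mathcal A$ on one side and a separate copy of all admissible walks on the other. If $s$ is a past record of $\alpha$ and $\alpha^s$ is admissible, join them by an edge of time $s$. Edges with the same time are disjoint. For $s=1,\dots,n$ in turn, match along every edge of time $s$ whose two ends are still free. This rule is modelled on the element matchings of discrete Morse theory [12].

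We prove the following statement by induction on $s$:

> Let $\omega$ be admissible and let $t$ be a future record of $\omega^t\in\mathcal A$. If $\omega$ is matched at time $s<t$, then $\omega^t$ is matched by time $s$.

The partner $\omega^s$ of $\omega$ was free before time $s$. By Lemma 2, $\omega'=\omega^{st}$ is admissible. Also $t$ is a future record of $(\omega')^t=\omega^s$. By induction, $\omega'$ was therefore free before time $s$. Since $\omega^t$ and $\omega'$ are joined by an edge of time $s$, the statement follows.

Apply it to $\omega=\alpha^t$. If $\alpha$ is free before time $t$, so is $\alpha^t$, and the two are matched at time $t$. ∎

A *bridge* is a walk that starts in its leftmost column and ends in its rightmost column. Its *span* is the difference of these columns. It is *strict* if each end is alone in its column. Adding a rightward step at each end, which we call *padding*, makes a bridge strict and creates no contact. Bridges are counted up to translation.

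Strict bridges factor uniquely, at columns containing a single site, into irreducible *pieces*, and $w$ is multiplicative over pieces. The pieces have total weight at most one, since otherwise $\sum_n Z_n\tilde z^n$ would diverge for some $\tilde z<z$. By renewal, the strict bridges of any given span also have weight at most one. Thus the weight $U(d)$ of those with span at most $d$ satisfies $U(d)\le d+1$.

An *arch* is a walk made of two legs, a bridge followed by a mirrored bridge, joined at the last visit to the rightmost column. For a walk divided into legs, or later into layers, let $I$ count the contacts not contained in a single part. Put
$$w^\circ=w\,e^{-\max(\beta,0)I}.$$
This weight omits any attraction between different parts.

**Lemma 4.** *For $d\ge2$, the arches whose legs have span at most $d$ have total $w^\circ$-weight at most $C(\log d)^2\,U(2d+2)$.*

*Proof.* Expand the weights by (6). For $\beta>0$, the weight $w^\circ$ uses only sets $\Xi$ whose pairs each lie within one leg. Let $t$ be the time at which the legs of an arch $\alpha$ meet. Reflection at $t$ creates no contact and preserves those within a leg. Thus, for either sign of $\beta$, both $\alpha$ and $\alpha^t$ are admissible in every term of the expansion. It suffices to map such arches to admissible bridges of the same length and span at most $2d$, with multiplicity $C(\log d)^2$.

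Let $T=x_t$, call $T-x$ the *depth*, and let $K$ be the smaller span of the two legs. If $K<8$, use the bridge $\alpha^t$. Column $T$ is then within distance 8 of one of its ends, and $T$ determines $\alpha$.

Otherwise step $t$ is vertical, and at the cost of a factor two we take it upward. Choose a power of two $y$ with $4y\le K<8y$. Read each leg outward from $t$. Let $r\le y$ be the least depth that either leg attains once it has reached depth $y$.

If $r<4$, put $s=t$. If $r\ge4$, choose a power of two $\rho$ with $r/8<\rho\le r/4$, and let $X$ be the least multiple of $\rho$ that is at least $T$. The zone has depth less than $r$. Between visits to it the depth therefore stays below $y$, so (T) holds. Take $s$ from Lemma 3.

In both cases map $\alpha$ to $\alpha^s$, and put $\Delta=T-x_s\le r/4$. Before time $s$ the image lies in columns $0,\dots,T-\Delta$. From time $s$ onward, a site of depth $j$ is sent to column $T-2\Delta+j$. Depths between $s$ and $t$ are less than $y$, and both legs have span at least $4y$. So the image is a bridge of span at most $2d$.

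It remains to bound the multiplicity. There are $C(\log d)^2$ choices for $y$, for $\rho$ (or the case $r<4$), and for the leg that attains $r$. Given these, we locate $T$ from the image.

- Suppose the second leg attains $r$. Take a multiple $\ell$ of $y/2$ in $(T-\Delta,\,T-2\Delta+y]$. The leftmost column visited after the first visit to $\ell$ lies in $[T-2\Delta,\,T-2\Delta+r]$.
- Suppose the first leg attains $r$. Take a multiple $\ell$ of $y/2$ in $[T-y,\,T-2\Delta)$. The rightmost column visited before the last visit to $\ell$ lies in $[T-r,\,T-\Delta]$.

In each case $\ell$ is within $9y$ of an end of the image, so it has boundedly many possible values. Each value locates $T$ to within $r$. If $r<4$, this leaves boundedly many arches. If $r\ge4$, it leaves boundedly many values of $X$, and for each the map of Lemma 3 is injective. ∎

*Proof of Theorem 2.* Prepend a rightward step to a half-plane walk of length at most $N$. Following [8], cut it at the last visit to its rightmost column, then at the last visit to the leftmost column of the remainder, and so on. The resulting *layers* are bridges up to reflection, with strictly decreasing spans. Let $k$ be their number. We first show that, for $\tau\ge1$,
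$$\sum_\omega w^\circ(\omega)\,\tau^{k}\le\exp(C\tau^2\log^5N).\tag{7}$$

We use the decoupling of [9, Secs. 2.3–2.4]. Pad the layers, and group those whose padded spans lie in $[d,2d)$, for $d=2,4,\dots$. For a piece of span $Y$ put $p=\min(1,Y/d)$, and let $q$ be the sum of $wp$ over all pieces. Since $e^{-Y/d}\le1-p/2$,
$$U(5d)\le e^5\sum_{i\ge0}(1-q/2)^i\le C/q.\tag{8}$$

In each layer of a group of $j$ layers, mark one piece, with weight $p$. The marking weights in a layer sum to at least one. Between consecutive marks lie two strings of pieces, which we call a *junction*. Unless one string is empty, a junction becomes an arch when its padding is removed.

Keep the avoidance and repulsion within each junction, and drop all other interactions between layers. This only increases the sum. By Lemma 4 and (8), the total weight $J$ of a junction satisfies $qJ\le C\log^2N$. The group has weight at most $z^{-2j}U(2d)^2q^jJ^{j-1}$.

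Normalize each of these factors to a probability measure. The spans of the even-numbered interior layers depend on disjoint marks and junctions, so they are independent and identically distributed. They decrease strictly with probability at most $1/\lfloor(j-1)/2\rfloor!$. Hence, with $L=C\log^2N$, one value of $d$ contributes at most
$$1+CN\sum_{j\ge1}\frac{\tau^jL^{j-1}}{\lfloor(j-1)/2\rfloor!}\le\exp(C\tau^2\log^4N).$$
Multiplying over the $O(\log N)$ values of $d$ gives (7). For $\beta\le0$ we have $w=w^\circ$, and (5) completes the proof.

Now let $\beta>0$. All later layers lie in the strip of the first. Fix them and sum over the first layer, using Lemma 1 in that strip. The modified paths are bridges of span at most $N+1$, whose total weight is at most $CN$. Repeating this layer by layer gives
$$\sum_{\omega\text{ with }k\text{ layers}}w^\circ e^{\beta_1I}\le(\Lambda/2)^k,\qquad\Lambda=CN.$$
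Put $\theta=\beta/\beta_1\le1/2$ and $\tau=\Lambda^{\theta/(1-\theta)}$. Hölder's inequality and (7) give
$$\sum w\le\Big(\sum w^\circ\tau^k\Big)^{1-\theta}\Big(\sum w^\circ e^{\beta_1I}\Lambda^{-k}\Big)^{\theta}\le\exp(CN^{4\theta}\log^5N).$$
Again (5) completes the proof. ∎

We next pass from fixed temperature to fixed energy. Put $\beta_{\max}=C_1\delta$, with $C_1$ chosen below, and take $\delta_0$ small enough that $C_1\delta_0\le\beta_0$. By Theorem 2 there is
$$Q=\exp(CN^{C\delta}\log^5N)$$
that bounds $\zeta_n$ for all $n\le2N$ and $\beta\le\beta_{\max}$. Let $\pi_\beta(m)=g_N(m)e^{\beta m}/Z_N(\beta)$.

**Lemma 5.** *There is $C_2$ such that, with $\beta_{\min}=-C_2\log Q$, every $m\le m_\delta$ satisfies $\pi_\beta(m)\ge Q^{-C}$ for some $\beta\in[\beta_{\min},\beta_{\max}]$.*

*Proof.* Put $n=N-13$, and let $\mathbb P_\beta$ be the law proportional to $w$ on $n$-step half-plane walks. By (4), $h_k\le CQh_n$ for $n\le k\le2n$. Applying (5) at length $2n$ therefore gives $h_n\ge Q^{-3}$.

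For $\beta\le0$, cutting at the first step that creates a contact gives $\mathbb P_\beta(m(\omega)\ge1)\le4ne^\beta Q^2/h_n$. Thus, for large $C_2$,
$$\mathbb P_{\beta_{\min}}(m(\omega)\le m)\ge1/2.\tag{9}$$

At the other end we use Kesten's pattern theorem [13]. Take any walk that joins two corners of a square and stays inside it. The theorem gives $a>0$ such that, for large $N$, all but a fraction $e^{-aN}$ of the $N$-step walks contain at least $aN$ translates of this pattern, each being the only part of the walk in its square.

Apply it to the first of the following two patterns in $[0,7]^2$, written in compass steps:
$$\mathrm{E\,N\,E\,N\,E\,S\,E\,E\,E\,N^6\,E},\qquad \mathrm{E\,N\,E\,N\,E\,E\,S\,E\,E\,N^6\,E}.$$
They differ in one interior site. The first has one contact and the second has none.

Given a tiling by $8\times8$ blocks of sites, call a block a *slot* if the walk meets it in exactly one of these patterns. Exchanging patterns in slots divides the walks into classes. On a class with $K$ slots, $m(\omega)$ is a constant plus a $\mathrm{Bin}(K,1/2)$ variable. Write $\bar m$ for its mean.

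At least $e^{-\delta^2N}c_N$ walks have $m$ or more contacts. Take $\delta_0^2<a$. Then, for one of the 64 translates of the tiling, at least $1/128$ of these walks have $K\ge aN/64$.

By Hoeffding's inequality, classes with $\bar m\le m-\delta N$ account for at most $e^{-2\delta^2N}c_N$ of them. So the classes with $K\ge aN/64$ and $\bar m>m-\delta N$ contain at least $e^{-2\delta^2N}c_N$ walks. The class average of $e^{\beta m(\omega)}$ is $e^{\beta\bar m}\cosh^K(\beta/2)$. Hence, for $0\le\beta\le1$,
$$Z_N(\beta)\ge c_Ne^{\beta m}\exp\big[(a\beta^2/640-\beta\delta-2\delta^2)N\big].$$

Choose $C_1$ so that the last factor is at least $e^{\delta^2N}$ at $\beta_{\max}$. The sum of $e^{\beta m(\omega)}$ over all $n$-step half-plane walks is $h_nz^{-n}\ge Q^{-5}Z_N(\beta)$. Those with fewer than $m$ contacts contribute at most $c_Ne^{\beta m}$. For small $\delta_0$ and large $N$ we have $e^{\delta^2N}\ge2Q^5$, so
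$$\mathbb P_{\beta_{\max}}(m(\omega)\ge m)\ge1/2.\tag{10}$$

By (9), (10) and continuity, there is a $\beta$ at which the events $m(\omega)\le m$ and $m(\omega)\ge m$ both have probability at least $1/2$. Take $\omega$ from the first event and $\omega'$ from the second. Such pairs have total weight at least $h_n^2/4$. The function
$$f(k)=m(\omega[0,k])+m(\omega'[0,n-k])$$
has $f(0)\ge m\ge f(n)$, and its increments are at most three in size. Thus $j=m-f(k)\in\{0,1,2\}$ for some $k$.

Mirror and reverse $\omega[0,k]$. Follow it by one step E, then $j$ blocks ENESEE, then $2-j$ blocks $\mathrm E^6$, and finally $\omega'[0,n-k]$. The result is an $N$-step walk with exactly $m$ contacts.

This walk and $k$ determine the two prefixes. By (4), the discarded continuations have total weight at most $CQ^2$. Therefore
$$z^Ne^{\beta m}g_N(m)\ge\frac{z^{13}e^{2\beta_{\min}}h_n^2}{CNQ^2}\ge Q^{-C}.$$
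Dividing by $\zeta_N\le Q$ proves the lemma. ∎

*Proof of Theorem 1.* Let the grid cover $[\beta_{\min},\beta_{\max}]$. Changing $\beta$ by $1/N$ changes $\pi_\beta(m)$ by at most a factor $e$. So each $m\le m_\delta$ has a grid point with $\pi_\beta(m)\ge\pi_*=Q^{-C}$.

We bound the variance by the usual martingale argument [11]. Fix $\beta$, a length $k\le N$, and a function $0\le f\le1$ on $k$-step walks. For an $n$-step walk $\eta$, let $\phi_n(\eta)$ be the sum of $f(\omega)w(\omega)/w(\eta)$ over its $k$-step extensions $\omega$. By (4), $\phi_n\le CQ$.

Multiply the population average of $\phi_n$ by $z^nA_n$. By the growth rule this is a martingale in $n$, and its final value $Y(f)$ has mean $\sum wf$. The weight $A_{n+1}$ is known before the $M$ independent draws are made. Hence
$$\operatorname{Var}Y(f)\le CNQ^2v/M,\qquad v=\max_{n\le N}\mathbb E(z^nA_n)^2 .$$
Taking $f=1$ gives $v\le Q^2+CNQ^2v/M$. For $M\ge Q^3$ we get $v\le2Q^2$, and so
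$$\operatorname{Var}Y(f)\le Q^5/M.\tag{11}$$

Take $M=\lceil\varepsilon^{-2}Q^{C_3}\rceil$ with $C_3$ large. There are $O(N\log Q)$ runs, so the cost is (1). Let $\mathbf 1_m$ be the indicator of level $m$ at length $N$. Then $H_\beta(m)/M=Y(\mathbf 1_m)/Y(1)$ and $\mathbb EY(1)=\zeta_N\ge1/C$.

By (11), Chebyshev's inequality and a union bound, all these ratios in the first pass are within $\pi_*/4$ of $\pi_\beta(m)$, except with probability $\varepsilon/8$. When they are, $\pi_{\beta(m)}(m)\ge\pi_*/2$ for every $m\le m_\delta$.

In the second pass, $Y=Y(\mathbf 1_m)$ then has relative standard deviation at most $\varepsilon/(8N)$. Since $g_N^{\rm est}(m)/g_N(m)=Y/\mathbb EY$, part (a) follows by another union bound.

For a set $\mathcal S$ of walks at level $m$, the output lies in $\mathcal S$ with probability $\mathbb E[Y(\mathbf 1_{\mathcal S})/Y]$, where $0/0=0$. The uniform probability is $\mathbb EY(\mathbf 1_{\mathcal S})/\mathbb EY$. These differ by at most $\mathbb E|1-Y/\mathbb EY|\le\varepsilon/8$. Adding the failure probability of the first pass proves (b).

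It remains to compare $m_\delta$ with the median. Each occurrence of the first pattern supplies a contact, so the median is at least $aN$. Apply the class construction to the walks at or above the median. By Hoeffding's inequality, classes with $K\ge aN/64$ and $\bar m\ge\text{median}-3\sqrt N$ hold a fixed positive fraction of all walks. For small $c$, Stirling's formula shows that a fraction at least $e^{-\delta^2N/2}$ of each such class exceeds $\bar m+2c\delta N$. Hence $m_\delta\ge\text{median}+c\delta N$. ∎

In conclusion, population growth over a grid of growth parameters gives a flat histogram and an accurate DOS on a range of order $N$ energy levels, at quasi-polynomial cost. For a fixed weak attraction the cost is a stretched exponential whose exponent vanishes with the attraction. The constants have not been optimized, and no simulations are reported. The guarantee does not reach the coil–globule transition or the collapsed phase, and the triangular lattice is not treated.
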